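\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\def\R{\mathbb R}
\def\E{\mathbb E}
\def\HH{\mathcal H}
\def\KK{\mathcal K}
\def\XX{\mathcal X}
\def\curl{\mathop{\rm curl}\nolimits}
\def\ddiv{\mathop{\rm div}\nolimits}

\title[Analyticity of ideal flows with prescribed endpoints]{On the analyticity and Gevrey class regularity of ideal flows with prescribed initial and final configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study classical solutions of the Euler equations for which the positions of the particles are given at two times. We prove that a two-dimensional flow is real-analytic near every particle, in the interior or on the boundary, near which its final configuration is real-analytic. The same holds in Gevrey and Sobolev classes. In three dimensions we obtain this under a sharp Jacobi condition along the particle, which is satisfied by every shortest path that can be prolonged as a shortest path.
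\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Let $M$ be a Riemannian manifold of dimension $d\in\{2,3\}$, with or without boundary, for instance the closure of a bounded Euclidean domain. An ideal fluid filling $M$ has a velocity $u$ and a pressure $p$ which obey
\begin{align}
&\partial_t u+\nabla_u u+\nabla p=0 &&\text{in } [0,T]\times M,\tag{E.1}\label{E1}\\
&\ddiv u=0 &&\text{in } [0,T]\times M,\tag{E.2}\label{E2}\\
&u\cdot \nu=0 &&\text{on } [0,T]\times\partial M.\tag{E.3}\label{E3}
\end{align}
Here $\nu$ is the inward unit normal, and the divergence refers to a fixed positive density $\mu$, normally the Riemannian volume. Let $X_t(a)$ be the position at time $t$ of the particle which starts at $a$. We call a solution \emph{classical} if $u\in C^1([0,T]\times M)$, if $p$ and $\nabla p$ are continuous, and if the maps $X_t$ are diffeomorphisms of $M$; the last requirement is automatic for compact $M$. In the two-point problem no velocity is given. One prescribes instead
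\begin{align}
X_0={\rm id},\qquad X_T=\eta. \tag{E.4}\label{E4}
\end{align}
This is the boundary condition of the least action principle: solutions of \eqref{E1}--\eqref{E4} are the critical points of
\begin{align}\label{eq:action}
\frac12\int_0^T\!\!\int_M|\dot X_t(a)|^2\,d\mu(a)\,dt
\end{align}
among paths of $\mu$-preserving diffeomorphisms from ${\rm id}$ to $\eta$ (cf.~\cite{A,Bre,EM}, and \cite[Section 5.2]{KMS} for open problems). A minimizer among $C^1$ paths is called a \emph{shortest path}.

This article is concerned with whether a solution must be as regular as its final configuration $\eta$. For analytic $\eta$ this is Hilbert's nineteenth problem for the functional \eqref{eq:action}. The classical theory \cite{Mo} does not apply, since \eqref{eq:action} contains no derivatives in $a$, and the Euler equations have no smoothing effect.

The earlier work may be grouped as follows.
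\begin{enumerate}
\item For the Cauchy problem, analyticity of the initial velocity persists (Bardos and Benachour~\cite{BB}) and propagates locally along trajectories (Alinhac and M\'etivier~\cite{AM}, Le Bail~\cite{Lb}). Kukavica and Vicol~\cite{KV} treated Gevrey classes up to the boundary. All these results start from a velocity which is known to be regular at one time.
\item Ebin and Marsden~\cite{EM} solved \eqref{E1}--\eqref{E4} for $\eta$ close to the identity in $H^r$, where $r>d/2+1$. For Sobolev metrics on full diffeomorphism groups, geodesics near the identity were shown to be as smooth as their endpoints in \cite{CK,KLT}. Bruveris~\cite{Bru} extended this to geodesics with non-conjugate endpoints, on manifolds without boundary.
\item The closest result to ours is due to Heslin~\cite{H} (see also \cite{DHM}). He proved that Sobolev solutions of the Euler equations on the flat two-torus, and axisymmetric solutions without swirl, have the Sobolev regularity of their endpoints.
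\item The exponential map of \eqref{eq:action} is Fredholm on surfaces, but not in three dimensions (cf.~\cite{EMP,BMP}). Preston~\cite{P1,P2} showed that in three dimensions conjugate points are detected by an ordinary differential equation along a single trajectory.
\end{enumerate}
We know of no earlier regularity theorem for \eqref{E1}--\eqref{E4} which covers the analytic or Gevrey classes, which is local in the labels, or which starts from a $C^1$ solution.

Let $\omega=du_0^\flat$ be the initial vorticity two-form. For $a\in M$ and $c\in H^1_0(0,T;T_aM)$ set
\begin{align}\label{eq:Q}
Q_a(c)=\int_0^T\Big(|dX_t(a)\,\dot c(t)|^2+\omega_a\big(c(t),\dot c(t)\big)\Big)\,dt .
\end{align}
In $\R^3$ the last term equals $\curl u_0(a)\cdot(c\times\dot c)$. We say that the \emph{Jacobi condition} holds at $a$ if
\begin{align}
Q_a(c)>0\quad\text{for every } c\neq0 \text{ with values in a linear hyperplane of } T_aM.\tag{J}\label{J}
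\end{align}
The Euler--Lagrange equation of $Q_a$ on a plane is the equation found in \cite{P2}. When $d=2$ the vectors $c$ and $\dot c$ in \eqref{J} are parallel, so \eqref{J} always holds. It also holds whenever $\omega_a=0$.

Throughout, $\XX$ stands for one of the classes $H^k$ with an integer $k\geq3$, $C^\infty$, or the Gevrey class $G^s$ with $s\geq1$. Thus $G^1$ is the analytic class. The manifold, its boundary, the metric, and $\mu$ are assumed smooth in the first two cases and of class $G^s$ in the third. Our main result is local.

\begin{theorem}\label{thm:local}
Let $u$ be a classical solution of \eqref{E1}--\eqref{E4}, and let $a_0$ be an interior or a boundary point of $M$. If $d=3$, assume \eqref{J} at $a_0$. If $\eta$ is of class $\XX$ near $a_0$, then for every $t\in[0,T]$ the map $X_t$ is of class $\XX$ near $a_0$, and $u(t)$ is of class $\XX$ near $X_t(a_0)$.
\end{theorem}

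\begin{theorem}\label{thm:global}
Let $M$ be compact, and let $u$ be a classical solution of \eqref{E1}--\eqref{E4} with $\eta$ of class $\XX$ on $M$. Then $X_t$ and $u(t)$ are of class $\XX$ on $M$, for all $t\in[0,T]$, in each of the following cases:
\begin{enumerate}
\item[(a)] $d=2$;
\item[(b)] $d=3$, and $u$ extends to a classical solution on an interval $[0,T']$, with $T'>T$, on which its flow is a shortest path;
\item[(c)] $d=3$, and $\int_0^T|\nabla u(t,X_t(a))|\,dt\leq1/3$ for all $a\in M$, where $|\cdot|$ is the operator norm;
\item[(d)] $M\subset\R^3$ is axisymmetric, $\mu$ is the Lebesgue measure, and $u$ is axisymmetric without swirl.
\end{enumerate}
\end{theorem}

\begin{remark}
Case (a) requires no smallness and no assumption on conjugate points. For example, on a compact analytic surface every classical flow whose particles all return to their starting points is analytic. Also, on a connected analytic surface, a flow whose initial vorticity vanishes on an open set, but not identically, is not in an analytic configuration at any positive time. By (c), the solution of \cite{EM} is analytic for every analytic $\eta$ in a fixed $H^r$ neighborhood of the identity, however small the radius of analyticity of $\eta$.
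\end{remark}

\begin{remark}\label{rem:sharp}
Condition \eqref{J} cannot be weakened in Theorem~\ref{thm:local}. Whenever it fails for a linear flow in $\R^3$, there are non-smooth solutions with the same endpoints and the same deformation $dX_t(0)$ (cf.~Proposition~\ref{prop:sharp}). These examples have infinite energy. We do not claim that \eqref{J} is necessary for a given flow on a compact manifold.
\end{remark}

The proof regards the whole trajectory of a particle as a single point of the Hilbert space $H^1(0,T;\R^d)$. Incompressibility, the Cauchy invariants, and \eqref{E4} then form a first order system in the labels, in which the pressure does not appear. The main point is that \eqref{J} makes this system \emph{elliptic}, and that the impermeability condition is then automatically a coercive boundary condition. The Cauchy invariants were used to prove analyticity for the Cauchy problem in \cite{ZF,CKV}. Our Gevrey norms combine the powers of a cut-off function introduced by K.~Kato~\cite{Ka} with the small weight on normal derivatives from \cite{KV}.

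\subsection*{Organization of the paper}
Section~\ref{sec:notation} sets up coordinates which move with a given particle. In Section~\ref{sec:local} we derive the system in the labels and deduce Theorem~\ref{thm:local} from Lemmas~\ref{lem:elliptic} and~\ref{lem:regularity}. These are proven in Sections~\ref{sec:linear} and~\ref{sec:nonlinear}. Section~\ref{sec:global} contains the proof of Theorem~\ref{thm:global} and the examples of Remark~\ref{rem:sharp}. Two auxiliary inequalities are collected in the Appendix.

\section{Notation and preliminary remarks}\label{sec:notation}

Along a trajectory, \eqref{E1} gives $\partial_t(X_t^*u^\flat)=d\big((\frac12|u|^2-p)\circ X_t\big)$. Hence $X_t^*u^\flat=u_0^\flat+d\phi_t$ for some $\phi_t\in C^1$. Together with \eqref{E2}, this yields
\begin{align}\label{eq:cauchy}
X_t^*\mu=\mu,\qquad d(X_t^*u^\flat)=X_t^*du^\flat=\omega .
\end{align}
The exterior derivatives are first taken in the sense of distributions. The last equality then holds pointwise, because both sides are continuous.

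\subsection*{Function spaces}
We write $\E=\R^d$ when working at an interior point and $\E=\{a\in\R^d:a_d\geq0\}$ at a boundary point. Let $B_r=\{a\in\E:|a|<r\}$. In both cases the directions $a_1,\dots,a_{d-1}$ are called tangential, and $\nabla'$ is the tangential gradient. For a tangential vector $h$ we set
\[
\Delta_hf=f(\cdot+h)-f,\qquad \Delta_h^2f=\Delta_hf+\Delta_{-h}f .
\]

Most functions below take values in a Hilbert space, whose norm is denoted by $|\cdot|$. The Sobolev inequalities, the Plancherel theorem, and the characterization of weak derivatives by difference quotients hold for such functions. Since $d\leq3$, we have $H^2\subset C^0\cap W^{1,4}$ on balls and half-balls. For $m\geq2$ the space $H^m$ is stable under bounded bilinear products and, locally, under composition with smooth maps.

A function $f$ is of class $G^s$ near a point if $|\partial^\alpha f|\leq C^{|\alpha|+1}|\alpha|!^s$ on a neighborhood, for all $\alpha$. A map $N$ between Hilbert spaces is of class $G^s$ near a point if $\|D^kN\|\leq C^{k+1}k!^s$ on a ball around it, for all $k$. The class $G^s$ is preserved by composition, by local inversion, and by solving ordinary differential equations (cf.~\cite{Ko1,Ko2}). We regard $M$ as a closed region in a manifold without boundary of the same class.

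\subsection*{Coordinates attached to a particle}
Fix $a_0\in M$ and a basis $e_1,\dots,e_d$ of $T_{a_0}M$. Put $\gamma(t)=X_t(a_0)$ and $E_j(t)=dX_t(a_0)e_j$. These are $C^1$ functions of $t$. If $a_0$ is an interior point, define
\[
\Psi_t(y)=\exp_{\gamma(t)}\Big(\sum_{j}y^jE_j(t)\Big).
\]
If $a_0\in\partial M$, choose $e_1,\dots,e_{d-1}$ tangent to $\partial M$ and $e_d$ pointing inward. Write $E_d=E'+\ell\,\nu$, with $E'$ tangent to $\partial M$ and $\ell>0$, and define
\[
\Psi_t(y)=\exp_z\big(\ell(t)\,y^d\,\nu(z)\big),\qquad
z=\exp^{\partial M}_{\gamma(t)}\Big(\sum_{j<d}y^jE_j(t)+y^dE'(t)\Big).
\]
In both cases $\Psi_t$ is a chart on a ball independent of $t$, in which $M$ corresponds to $\E$. Moreover $\Psi_t(0)=\gamma(t)$ and $\partial_j\Psi_t(0)=E_j(t)$. Define $g_{ij}$, $b_i$, and $\rho$ by
\[
g_{ij}=\langle\partial_i\Psi,\partial_j\Psi\rangle,\qquad b_i=\langle\partial_t\Psi,\partial_i\Psi\rangle,\qquad \Psi_t^*\mu=\rho(t,y)\,dy .
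\]
The functions $g_{ij}$, $b_i$, $\rho$, and $\partial_t\rho$ are continuous in $t$. They are smooth, respectively of class $G^s$, in $y$, uniformly in $t$.

The flow in these coordinates is
\begin{align}\label{eq:Y}
Y(t,a)=\Psi_t^{-1}\circ X_t\circ\Psi_0(a).
\end{align}
The functions $Y,\dot Y,\nabla Y,\nabla\dot Y$ are continuous for small $a\in\E$, and
\begin{align}\label{eq:normalization}
Y(0,a)=a,\qquad Y(t,0)=0,\qquad \nabla Y(t,0)=I,\qquad Y^d=0\ \text{ on }\partial\E .
\end{align}
With summation over repeated indices, we have
\begin{align}\label{eq:momentum}
X_t^*u^\flat=\big(g_{ij}(t,Y)\dot Y^j+b_i(t,Y)\big)\,dY^i .
\end{align}

\section{Local regularity of the flow}\label{sec:local}

Let $\HH=H^1(0,T;\R^d)$ and $\HH_*=\{w\in\HH:w^d\equiv0\}$. We view $Y$ as a $C^1$ function of $a$ with values in $\HH$. By \eqref{eq:normalization} it maps $\partial\E$ into $\HH_*$.

The exterior derivative of \eqref{eq:momentum} equals $\Omega(Y,\nabla Y)$, where for $Y\in\HH$ and $P=(P_1,\dots,P_d)\in\HH^d$ we set
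\[
\Omega(Y,P)=\Big(g_{ij}\dot P^j_k+\big(\partial_lg_{ij}\,\dot Y^j+\partial_lb_i\big)P^l_k\Big)P^i_n\,da^k\wedge da^n .
\]
The coefficients are evaluated at $(t,Y(t))$. Let $\Pi f=f-T^{-1}\int_0^Tf\,dt$, and define
\[
N(Y,P)=\Big(\rho(\cdot,Y)\det P,\ \ \Pi\,\Omega(Y,P),\ \ P|_{t=0},\ \ P|_{t=T}\Big),
\]
with values in $\KK=H^1(0,T)\times L^2(0,T;\Lambda^2\R^d)\times\R^{d\times d}\times\R^{d\times d}$. By \eqref{eq:cauchy} the form $\Omega(Y,\nabla Y)$ does not depend on $t$. Therefore
\begin{align}\label{eq:system}
N(Y,\nabla Y)=F(a):=\Big(\rho(0,a),\ 0,\ I,\ \nabla(\Psi_T^{-1}\circ\eta\circ\Psi_0)(a)\Big).
\end{align}

The map $N$ is smooth, respectively of class $G^s$, near $(0,I)$. Indeed, $H^1(0,T)$ is an algebra embedded in $C[0,T]$, and each term of $\Omega$ contains at most one time derivative. Thus $N$ is built from bounded multilinear maps and the operators $Y\mapsto f(\cdot,Y)$, where $f$ is one of the coefficients. The $k$-th derivative of such an operator is multiplication by $\partial_y^kf(\cdot,Y)$. In the Gevrey case this function is bounded by $C^{k+1}k!^s$ in $C[0,T]$, and also in $H^1(0,T)$ when $f=\rho$.

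We linearize $N$ with respect to $P$ at $(0,I)$. Let $G_{ij}(t)=g_{ij}(t,0)=\langle E_i(t),E_j(t)\rangle$. At $a=0$, the identities \eqref{eq:cauchy} say that $\rho(t,0)=\rho_0$ is constant and that $(\partial_lb_i-\partial_ib_l)(t,0)=\omega_{a_0}(e_l,e_i)$. Writing $A_j=D_{P_j}N(0,I)$, we find
\begin{align}\label{eq:L}
Lw:=\sum_{j=1}^dA_j\partial_jw=\Big(\rho_0\ddiv w,\ \ \Pi\,d\sigma(w),\ \ \nabla w|_{t=0},\ \ \nabla w|_{t=T}\Big).
\end{align}
Here $\ddiv w=\partial_iw^i$, and $\sigma(w)=\sigma_i(w)\,da^i$ is given by
\[
\sigma_i(w)=G_{ij}\dot w^j+\omega_{a_0}(w,e_i).
\]
The link with the Jacobi condition is the identity
\begin{align}\label{eq:Qsigma}
Q_{a_0}(c)=\int_0^T\sigma_i(c)\,\dot c^{\,i}\,dt=\int_0^T\Pi\sigma_i(c)\,\dot c^{\,i}\,dt,\qquad c\in H^1_0(0,T;\R^d),
\end{align}
in which the second equality holds because $\dot c$ has mean zero.

The next definition and Lemma~\ref{lem:regularity} apply to arbitrary real Hilbert spaces $\HH$, $\KK$ and a closed subspace $\HH_*\subset\HH$. Call $w\in H^1(\E;\HH)$ \emph{admissible} if it has compact support and its trace on $\partial\E$ lies in $\HH_*$. An operator $L=\sum_jA_j\partial_j$, with bounded $A_j\colon\HH\to\KK$, is \emph{elliptic} if
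\begin{align}
|v|&\leq C|A_dv|&&\text{for all }v\in\HH,\label{ell1}\\
\|\nabla w\|_{L^2(\E)}&\leq C\|Lw\|_{L^2(\E)}&&\text{for all admissible }w.\label{ell2}
\end{align}

\begin{lemma}\label{lem:elliptic}
If \eqref{J} holds at $a_0$, then the operator \eqref{eq:L} is elliptic.
\end{lemma}

\begin{lemma}\label{lem:regularity}
Let $d\in\{2,3\}$, and let $Y\in C^1(B_r;\HH)$ map $B_r\cap\partial\E$ into $\HH_*$. Assume that
\[
N(a,Y,\nabla Y)=F(a),
\]
where $N$ is a smooth $\KK$-valued map near $U_0=(0,Y(0),\nabla Y(0))$. Assume also that $L=\sum_jD_{P_j}N(U_0)\,\partial_j$ is elliptic. Then the following hold near $a=0$.
\begin{enumerate}
\item[(i)] If $F\in H^k$ for an integer $k\geq2$, then $Y\in H^{k+1}$.
\item[(ii)] If $F\in C^\infty$, then $Y\in C^\infty$.
\item[(iii)] If $N$ and $F$ are of class $G^s$, then so is $Y$.
\end{enumerate}
\end{lemma}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
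Condition \eqref{J} holds at $a_0$ in both dimensions. Let $\XX'=H^{k-1}$ if $\XX=H^k$, and $\XX'=\XX$ otherwise. The right side of \eqref{eq:system} is of class $\XX'$. By the two lemmas, $Y$ is of class $\XX$ near $0$ with values in $\HH$. Evaluation at time $t$ is bounded on $\HH$, so \eqref{eq:Y} shows that $X_t$ is of class $\XX$ near $a_0$ for every $t$.

It remains to treat the velocity. Since
\[
\omega=\frac1T\int_0^T\Omega(Y,\nabla Y)\,dt,
\]
the form $\omega$ is of class $\XX'$ near $a_0$. Fix $t$. Then $du^\flat(t)=(X_t^{-1})^*\omega$ is of class $\XX'$ near $\gamma(t)$; in the Sobolev case we use here that $k>d/2+1$. Take normal coordinates at $\gamma(t)$, or boundary normal coordinates if $\gamma(t)\in\partial M$. In these coordinates $u(t)$ is a $C^1$ solution of the system
\[
(\ddiv u,\ du^\flat)=(0,\ (X_t^{-1})^*\omega),\qquad u^d=0\ \text{ on }\partial\E .
\]
This has the form required in Lemma~\ref{lem:regularity}, with $\HH=\R^d$, $\HH_*=\R^{d-1}\times\{0\}$, and $L$ the Euclidean div--curl operator. For this operator \eqref{ell1} is clear. The bound \eqref{ell2} follows from the Plancherel theorem, after an odd reflection of $w^d$ and an even reflection of the other components. Hence $u(t)$ is of class $\XX$ near $\gamma(t)$.
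\end{proof}

\section{The linear estimate}\label{sec:linear}

In this section we prove Lemma~\ref{lem:elliptic}. We write $Q=Q_{a_0}$ and $\HH_0=H^1_0(0,T;\R^d)$. On $\HH_0$ the norm $|c|$ is equivalent to $\|\dot c\|_{L^2(0,T)}$.

\subsection*{Uniform positivity}
There is $\kappa>0$ such that
\begin{align}\label{eq:coercive}
Q(c)\geq\kappa|c|^2\qquad\text{for all }\xi\neq0\text{ and }c\in H^1_0(0,T;\xi^\perp).
\end{align}
Otherwise there are unit vectors $\xi_n$ and $c_n\in H^1_0(0,T;\xi_n^\perp)$ with $|c_n|=1$ and $Q(c_n)\to0$. Along a subsequence $\xi_n\to\xi$, and $c_n\to c$ weakly in $\HH_0$ and uniformly. The vorticity term in \eqref{eq:Q} converges and the other term is lower semicontinuous. Thus $Q(c)\leq0$, and $c=0$ by \eqref{J}. But then $\int_0^TG\dot c_n\cdot\dot c_n\,dt\to0$, which contradicts $|c_n|=1$.

\subsection*{The normal direction}
Let $v\in\HH$. By \eqref{eq:L}, the quantity $|A_dv|$ controls $v^d$ in $H^1(0,T)$, the values $v(0)$ and $v(T)$, and $\Pi\sigma_i(v)$ in $L^2(0,T)$ for $i<d$. Let $c$ be obtained from $(v^1,\dots,v^{d-1},0)$ by subtracting the affine function of $t$ with the same end values. Then $c\in\HH_0$ has values in a hyperplane, and $|v-c|\leq C|A_dv|$. By \eqref{eq:Qsigma} and \eqref{eq:coercive},
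\[
\kappa|c|^2\leq\sum_{i<d}\int_0^T\Pi\sigma_i(c)\,\dot c^{\,i}\,dt\leq C|A_dv|\,|c| .
\]
This proves \eqref{ell1}.

\subsection*{The tangential directions}
Let $w$ be admissible, and let $\|\cdot\|$ denote the norm in $L^2(\E)$. The function $(1-t/T)w|_{t=0}+(t/T)w|_{t=T}$ is admissible, and its gradient is bounded by $C\|Lw\|$. After subtracting it, we may assume that $w$ takes values in $\HH_0$.

If $\E$ is a half-space, reflect $w^d$ oddly and the other components evenly; the result is in $H^1(\R^d;\HH_0)$. The Leray projection in the variable $a$ preserves these parities. In either case it gives a decomposition $w=v+z$ in $H^1(\E;\HH_0)$ with
\begin{align}\label{eq:leray}
\ddiv v=0,\qquad v^d=0\ \text{ on }\partial\E,\qquad \|\nabla z\|\leq C\|\ddiv w\|\leq C\|Lw\| .
\end{align}

Fix $j<d$ and set $W=\partial_jv$. Now extend $v$ and $W$ \emph{by zero} outside $\E$. Since the normal trace of $v$ vanishes, the extension of $v$ is divergence free in $\R^d$. Since $\partial_j$ is tangential, so is the extension of $W$, which belongs to $L^2(\R^d;\HH_0)$. Thus for almost every $\xi$ the real and imaginary parts of $\widehat W(\xi)$ lie in $H^1_0(0,T;\xi^\perp)$. The form $Q$ is independent of $a$ and involves no derivatives in $a$. Therefore, as in the classical proof of G\aa rding's inequality from the Legendre--Hadamard condition, the Plancherel theorem and \eqref{eq:coercive} give
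\begin{align}\label{eq:garding}
\kappa\|W\|^2\leq\int_\E Q(W(a))\,da=\int_\E\int_0^T\partial_j\varsigma_i\,\dot W^i\,dt\,da ,
\end{align}
where $\varsigma=\Pi\sigma(v)\in H^1(\E;L^2(0,T))$ and we used \eqref{eq:Qsigma}.

Write $\partial_j\varsigma_i=(\partial_j\varsigma_i-\partial_i\varsigma_j)+\partial_i\varsigma_j$. The last term does not contribute to \eqref{eq:garding}: the function $\varsigma_j$ has an $H^1$ extension to $\R^d$, and the zero extension of $\dot W$ is divergence free. Hence, by \eqref{eq:L} and \eqref{eq:leray},
\[
\|W\|\leq C\|d\varsigma\|\leq C\|\Pi\,d\sigma(w)\|+C\|\nabla z\|\leq C\|Lw\| .
\]
It follows that $\|\nabla'w\|\leq C\|Lw\|$. Finally, \eqref{ell1} gives $\|\partial_dw\|\leq C\|Lw\|+C\|\nabla'w\|$. This proves \eqref{ell2} and the lemma.\qed

\section{The nonlinear estimates}\label{sec:nonlinear}\label{sec:nl}

Here we prove Lemma~\ref{lem:regularity}. We pass from $C^1$ to $H^3$, then to higher Sobolev spaces, and lastly to the Gevrey classes.

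\subsection*{Normal derivatives and rescaling}
By \eqref{ell1}, the operator $A_d$ has the bounded left inverse $A_d^\dagger=(A_d^*A_d)^{-1}A_d^*$. Hence for any $w$,
\begin{align}\label{eq:normal:lin}
\partial_dw=A_d^\dagger\Big(Lw-\sum_{j<d}A_j\partial_jw\Big).
\end{align}
Apply \eqref{ell2} to tangential derivatives, and then use \eqref{eq:normal:lin} inductively on the number of normal derivatives. This gives
\begin{align}\label{eq:Hm}
\|\nabla w\|_{H^m}\leq C_m\|Lw\|_{H^m}\qquad\text{for admissible }w\in H^{m+1}.
\end{align}
Also, the implicit function theorem applied to $A_d^\dagger(N-F)=0$ provides a smooth map $\Phi$ such that, near $a=0$,
\begin{align}\label{eq:normal}
\partial_dY=\Phi(\Xi),\qquad \Xi=(a,Y,\nabla'Y,F).
\end{align}

For small $\delta>0$ and $a\in B_1$ set
\[
V(a)=\frac{Y(\delta a)-Y(0)}{\delta},\qquad Z(a)=\big(\delta a,\,Y(0)+\delta V(a)\big),\qquad U=(Z,\nabla V).
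\]
Then $N(U)=F_\delta:=F(\delta\,\cdot)$, and $V$ maps $B_1\cap\partial\E$ into $\HH_*$. Let
\[
\vartheta=\sup_{B_1}|U-U_0|,\qquad \vartheta_m=\|U-U_0\|_{H^m(B_1)} .
\]
Since $Y\in C^1$, we have $\vartheta\to0$ as $\delta\to0$. If $Y\in H^{m+1}$ with $m\geq2$, then $\|\nabla^mU\|_{L^2(B_1)}=O(\delta^{m-d/2})$, and by interpolation $\vartheta_m\to0$ as well.

Fix a smooth function $0\leq\chi\leq1$ which is supported in $B_{3/4}$ and equals $1$ on $B_{1/2}$. Below, $h$ is a small tangential vector and $n$ is the order of a derivative. No constant depends on $h$ or $n$. Constants denoted by $C_0$ are also independent of $\delta$, and of the parameter $\epsilon$ introduced later.

\subsection*{The $H^3$ estimate}
Assume that $F\in H^2$. We have
\begin{align}\label{eq:difference}
\Delta_hF_\delta=\Big(\int_0^1DN(U+\theta\Delta_hU)\,d\theta\Big)\Delta_hU ,
\end{align}
and therefore
\[
|L\Delta_hV|\leq C_0\vartheta|\nabla\Delta_hV|+|\Delta_hF_\delta|+C|h| .
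\]
Apply \eqref{ell2} to $\widetilde\chi\Delta_hV$, where the cut-off $\widetilde\chi$ is supported in $B_1$ and equals $1$ on $B_{7/8}$. For small $\delta$ the first term on the right is absorbed, and $\|\widetilde\chi\nabla\Delta_hV\|_{L^2}\leq C|h|$. Hence $\nabla'\nabla V\in L^2(B_{7/8})$. In particular, $\|\Delta_h^2V\|_{L^2(B_{3/4})}\leq C|h|^2$.

Next, Taylor's formula gives
\[
\Delta_h^2F_\delta=DN(U)\Delta_h^2U+O\big(|\Delta_hU|^2+|\Delta_{-h}U|^2\big).
\]
Note that $\Delta_h^2Z=(0,\delta\Delta_h^2V)$ and $\|\Delta_h^2F_\delta\|_{L^2(B_{3/4})}\leq C|h|^2$. Set
\[
S=\|\chi^2\Delta_h^2U\|_{L^2},\qquad J=\|\chi\Delta_hU\|_{L^4}^2+\|\chi\Delta_{-h}U\|_{L^4}^2 .
\]
Both are finite. Applying \eqref{ell2} to $\chi^2\Delta_h^2V$, we obtain
\[
S\leq C_0\vartheta S+C_0J+C|h|^2 .
\]
Lemma~\ref{lem:interpolation}, applied to $U-U_0$, gives $J\leq C_0\vartheta S+C|h|^2$. For small $\delta$ we conclude that $S+J\leq C|h|^2$. Let $h\to0$ along each tangential direction and polarize. This shows that, near $0$,
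\begin{align}\label{eq:tangential}
\nabla'\nabla Y\in L^4,\qquad \nabla'\nabla'\nabla Y\in L^2 .
\end{align}

The remaining derivatives come from \eqref{eq:normal}. By \eqref{eq:tangential} and $F\in H^2\subset W^{1,4}$, we have $\Xi\in W^{1,4}$ and $\nabla'\nabla\Xi\in L^2$. The chain rule then gives $\partial_dY\in W^{1,4}$ and $\nabla'\nabla\partial_dY\in L^2$. Consequently $\partial_d^2\Xi\in L^2$, so that $\Xi\in H^2$. Using \eqref{eq:normal} once more, we get $\partial_dY\in H^2$. Thus $Y\in H^3$ near $0$.

\subsection*{Higher Sobolev estimates}
Let $m\geq2$, and assume that $Y,F\in H^{m+1}$ near $0$. For small $\delta$, the part of the integral in \eqref{eq:difference} which acts on $\nabla\Delta_hV$ differs from $(A_1,\dots,A_d)$ by at most $C_0\vartheta_m$ in $H^m(B_{7/8})$. The differences $\Delta_hZ$, $\Delta_hV$, and $\Delta_hF_\delta$ are $O(|h|)$ in the same space. Applying \eqref{eq:Hm} to $\chi\Delta_hV$, we obtain
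\[
\|\chi\nabla\Delta_hV\|_{H^m}\leq C_0\vartheta_m\|\chi\nabla\Delta_hV\|_{H^m}+C|h| .
\]
Choosing $\delta$ small, depending on $m$, we get $\nabla'Y\in H^{m+1}$ near $0$. Then $\Xi\in H^{m+1}$, and \eqref{eq:normal} shows that $Y\in H^{m+2}$. By induction, (i) follows.

The bounds \eqref{ell1}--\eqref{ell2} survive small perturbations of the operators $A_j$. Moreover, by translation, \eqref{ell2} on the half-space implies \eqref{ell2} on $\R^d$. Hence (i) applies at every point of a fixed neighborhood of $0$, which proves (ii).

\subsection*{The Gevrey class estimate}
Assume that $N$ and $F$ are of class $G^s$. By (ii), $V$ is smooth on $\overline{B_1}$ for small $\delta$. From now on $\|\cdot\|$ is the norm in $H^2(B_1)$. For $0<\epsilon\leq1$ and $n\geq1$ define
\begin{align}\label{eq:seminorm}
[f]_n=\frac1{n!^s}\sum_{|\alpha|=n}\epsilon^{\alpha_d}\,\|\chi^n\partial^\alpha f\|,\qquad x_n=\sum_{j=1}^d[\partial_jV]_n ,
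\end{align}
and let $x_0=1+\sum_j\|\partial_jV\|$. Write each $\alpha$ of length $n$ as $\beta+e_j$, and note that $\epsilon^{\alpha_d}\leq\epsilon^{\beta_d}$. Since $s\geq1$, we find
\begin{align}\label{eq:lower}
\frac{n}{n!^s}\sum_{|\alpha|=n}\epsilon^{\alpha_d}\|\chi^{n-1}\partial^\alpha V\|\leq x_{n-1},\qquad [Z]_n\leq Cx_{n-1},\qquad [U]_n\leq C(x_n+x_{n-1}).
\end{align}

Let $|\alpha|=n$. If $\alpha_d=0$, then $\chi^n\partial^\alpha V$ is admissible, and \eqref{eq:Hm} yields
\[
\sum_{j=1}^d\|\chi^n\partial^\alpha\partial_jV\|\leq C_0\|\chi^n\partial^\alpha LV\|+Cn\|\chi^{n-1}\partial^\alpha V\| .
\]
If $\alpha_d\geq1$, then \eqref{eq:normal:lin} yields
\[
\sum_{j=1}^d\|\chi^n\partial^\alpha\partial_jV\|\leq C_0\|\chi^n\partial^\alpha LV\|+C_0\sum_{j<d}\|\chi^n\partial^{\alpha-e_d+e_j}\partial_dV\| .
\]
The multi-index $\alpha-e_d+e_j$ has length $n$ and contains one normal derivative fewer than $\alpha$, so we gain a factor $\epsilon$. Multiplying by $\epsilon^{\alpha_d}/n!^s$, summing over $\alpha$, and using \eqref{eq:lower}, we arrive at
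\[
x_n\leq C_0[LV]_n+C_0\,\epsilon\,x_n+Cx_{n-1}.
\]
We now fix $\epsilon$ so that $C_0\epsilon\leq1/2$. Then
\begin{align}\label{eq:gevrey:lin}
x_n\leq 2C_0[LV]_n+Cx_{n-1}.
\end{align}

To bound $[LV]_n$, differentiate the equation $N(U)=F_\delta$. With $A=(A_1,\dots,A_d)$, this gives
\[
\partial^\alpha LV=\partial^\alpha F_\delta-\big(D_PN(U)-A\big)\nabla\partial^\alpha V-D_ZN(U)\,\partial^\alpha Z-\Sigma_\alpha ,
\]
where $\Sigma_\alpha=\partial^\alpha N(U)-DN(U)\partial^\alpha U$. The first term contributes at most $R^n$ to $[LV]_n$, for some $R$ independent of $n$, because $F\in G^s$ and $\|\chi^n\|\leq C^n$. The second contributes at most $C_0\vartheta_2x_n$. We fix $\delta$ so small that this is absorbed in \eqref{eq:gevrey:lin}. The third contributes at most $Cx_{n-1}$, and the fourth is estimated by Lemma~\ref{lem:composition}. After increasing $R$, we obtain for all $n\geq1$
\begin{align}\label{eq:recursion}
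x_n\leq Rx_{n-1}+R^n+\sum_{k=2}^nR^k\sum_{\substack{n_1+\dots+n_k=n\\ n_i\geq1}}\ \prod_{i=1}^k(x_{n_i}+x_{n_i-1}).
\end{align}

For $0<\tau\leq1$ let $S_q=\sum_{n=1}^qx_n\tau^n$, with $S_0=0$. In the last sum of \eqref{eq:recursion} we have $n_i\leq n-1$. Therefore
\[
S_q\leq R\tau(x_0+S_{q-1})+\sum_{n\geq1}(R\tau)^n+\sum_{k\geq2}R^k\big(2S_{q-1}+x_0\tau\big)^k .
\]
Let $K=Rx_0+R+1$. If $S_{q-1}\leq K\tau$, then the right side is at most $(K-1)\tau+O(\tau^2)$, uniformly in $q$. For a sufficiently small fixed $\tau$, it follows by induction that $S_q\leq K\tau$ for all $q$. By \eqref{eq:seminorm} and the Sobolev inequality,
\[
\sup_{B_{1/2}}|\partial^\alpha\nabla V|\leq C\,\frac{|\alpha|!^s}{(\epsilon\tau)^{|\alpha|}}
\]
for all $\alpha$. This proves (iii) and completes the proof of Lemma~\ref{lem:regularity}.\qed

\section{Global regularity and the Jacobi condition}\label{sec:global}

We first verify \eqref{J} for shortest paths. Localized variations of this kind were used in \cite{P1,P2}; we include a proof which is valid for classical solutions.

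\begin{lemma}\label{lem:shortest}
In case {\rm (b)} of Theorem~\ref{thm:global}, condition \eqref{J} holds at every point of $M$.
\end{lemma}

\begin{proof}
Let $Q_a'$ be the form \eqref{eq:Q} on the interval $[0,T']$. Let $w(t,a)$ be a smooth divergence free field, compactly supported in $(0,T')\times(M\setminus\partial M)$. Denote by $\varphi_t^\lambda$ the time-$\lambda$ flow of $w(t,\cdot)$. The field $\zeta=(\partial_t\varphi^\lambda_t)\circ(\varphi^\lambda_t)^{-1}$ is divergence free, and
\[
\zeta=\int_0^\lambda(\varphi_t^\theta)_*\dot w\,d\theta=\lambda\dot w-\frac{\lambda^2}2[w,\dot w]+O(\lambda^3).
\]
The path $X_t\circ\varphi_t^\lambda$ has the same endpoints as $X_t$. After a change of variables, its action equals $\frac12\iint|\dot X_t+dX_t\,\zeta|^2$. Since $X_t^*u^\flat=u_0^\flat+d\phi_t$, the cross term is $\iint u_0^\flat(\zeta)$. Now $\iint u_0^\flat(\dot w)=0$, and an integration by parts gives $\int_Mu_0^\flat([w,\dot w])=-\int_M\omega(w,\dot w)$. Thus the action changes by
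\[
\frac{\lambda^2}2\int_MQ'_a(w(\cdot,a))\,d\mu(a)+O(\lambda^3),
\]
and minimality implies that this integral is nonnegative.

Take coordinates $y$ near an interior point, with $\mu=\rho\,dy$. Let $\xi$ be a unit vector, $c\in C_c^\infty((0,T');\xi^\perp)$, and $\psi$ a test function. The field
\[
w^i=\frac1{n\rho}\,\partial_j\Big(\psi(y)\sin(n\,\xi\cdot y)\,(c^i\xi^j-c^j\xi^i)\Big)=\frac\psi\rho\cos(n\,\xi\cdot y)\,c^i+O(n^{-1})
\]
is divergence free. Letting $n\to\infty$, we get $\int\rho^{-1}\psi^2Q_y'(c)\,dy\geq0$. Since $\psi$ is arbitrary, density and continuity show that $Q'_a\geq0$ on $H^1_0(0,T';\xi^\perp)$, for every $a\in M$ and every $\xi$.

Suppose now that $c\in H^1_0(0,T;\xi^\perp)$ and $Q_a(c)\leq0$. Its extension by zero minimizes $Q'_a$ on $H^1_0(0,T';\xi^\perp)$. The Euler--Lagrange equation states that the restriction of $\sigma(c)$ to $\xi^\perp$ is constant in time. This constant is zero, because $c$ vanishes on $(T,T')$. Hence $c$ solves a homogeneous linear first order system with $c(0)=0$, and so $c=0$.
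\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:global}]
Since $M$ is compact and $X_t$ is onto, it suffices to obtain the conclusion of Theorem~\ref{thm:local} at every point. Case (a) is immediate, and (b) follows from Lemma~\ref{lem:shortest}.

In case (c), let $K\leq1/3$ be the value of the integral at $a$. Then $e^{-K}|v|\leq|dX_t(a)v|\leq e^K|v|$ for all $v\in T_aM$. Averaging \eqref{eq:cauchy} in time, we get $|\omega_a(v,v')|\leq 2KT^{-1}e^{2K}|v||v'|$. The Poincar\'e inequality then gives
\[
Q_a(c)\geq\Big(e^{-2K}-\frac{2K}\pi e^{2K}\Big)\int_0^T|\dot c|^2\,dt\geq\frac1{20}\int_0^T|\dot c|^2\,dt ,
\]
so that \eqref{J} holds.

In case (d), the vorticity is continuous and azimuthal. Thus it vanishes on the axis, and \eqref{J} holds there. Off the axis, the meridional velocity is a classical solution of \eqref{E1}--\eqref{E3} in two dimensions with $\mu=r\,dr\,dz$, and Theorem~\ref{thm:local} applies to it.
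\end{proof}

We conclude with the sharpness of \eqref{J}. The solutions below are the classical Kelvin waves (cf.~\cite{CC}), written in Lagrangian variables.

\begin{proposition}\label{prop:sharp}
Let $X_t(a)=\Lambda(t)a$ be the flow of a smooth solution in $\R^3$ for which \eqref{J} fails. Then there are a unit vector $\xi$ and a smooth nonzero curve $c\in H^1_0(0,T;\xi^\perp)$ such that, for every $f\in C^1(\R)$,
\[
\widetilde X_t(a)=\Lambda(t)\big(a+f(\xi\cdot a)\,c(t)\big)
\]
is the flow of a classical solution, with $\widetilde X_0={\rm id}$ and $\widetilde X_T=X_T$.
\end{proposition}

\begin{proof}
Let $\lambda(\xi)$ be the minimum of $Q(c)$ over $c\in H^1_0(0,T;\xi^\perp)$ with $\|c\|_{L^2}=1$. This is a continuous function on the unit sphere. It is positive when $\xi\perp\curl u_0$, because $\omega$ then vanishes on $\xi^\perp$. It is nonpositive somewhere, because \eqref{J} fails. Hence $\lambda(\xi)=0$ for some $\xi$. For a corresponding minimizer $c$, the restriction of $\sigma(c)$ to $\xi^\perp$ is constant in time. Thus $c$ is smooth and $\xi\wedge\sigma(c)$ is constant.

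Since $c\cdot\xi=0$, the map $\widetilde X_t$ is a volume preserving diffeomorphism. A direct computation, in which the terms quadratic in $f'$ vanish because $\xi\wedge\xi=0$, gives
\[
d\big(\partial_t\widetilde X\cdot d\widetilde X\big)=\omega+f'(\xi\cdot a)\,\xi\wedge\sigma(c).
\]
The right side is independent of $t$. Hence the continuous one-form $\partial_t^2\widetilde X\cdot d\widetilde X$ is closed. It therefore equals $-d(p\circ\widetilde X_t)$ for a $C^1$ function $p$, which is \eqref{E1}.
\end{proof}

If $f(0)=f'(0)=0$, then $d\widetilde X_t(0)=\Lambda(t)$ for all $t$. The final configuration is linear, while at the times when $c(t)\neq0$ the map $\widetilde X_t$ is no more regular than $f$. For the rigid rotation with unit angular velocity, the isoperimetric inequality shows that \eqref{J} holds exactly when $T<\pi$.

\appendix
\section{}\label{sec:appendix}

We keep the notation of Section~\ref{sec:nl}.

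\begin{lemma}\label{lem:interpolation}
Let $f$ be a continuous Hilbert space valued function on $B_1$ with $|f|\leq\vartheta\leq1$. For small tangential $h$ we have
\[
\|\chi\Delta_{\pm h}f\|_{L^4}^2\leq C\vartheta\,\|\chi^2\Delta_h^2f\|_{L^2}+C|h|^2 ,
\]
where $C$ depends only on $\chi$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat the plus sign. Let $g=\Delta_hf$, and denote translation by $-h$ with a subscript minus, so that $g-g_-=\Delta_h^2f$. Set $I=\int\chi^4|g|^4$ and $S=\|\chi^2\Delta_h^2f\|_{L^2}$. Summation by parts gives
\begin{align*}
I&=\int\big\langle\chi_-^4|g_-|^2g_--\chi^4|g|^2g,\ f\big\rangle\\
&\leq C\vartheta\int\chi^4\big(|g|^2+|g_-|^2\big)|\Delta_h^2f|+\vartheta\int|\chi^4-\chi_-^4|\,|g_-|^3 .
\end{align*}
We have $\chi^2\leq2\chi_-^2+C|h|^2$ and $|\chi^4-\chi_-^4|\leq C|h|\chi_-^3+C|h|^4$. Since $|g|\leq2$, the H\"older inequality yields
\[
I\leq C\vartheta S\big(I^{1/2}+|h|^2\big)+C|h|I^{3/4}+C|h|^4 .
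\]
By Young's inequality, $I\leq C\vartheta^2S^2+C|h|^4$.
\end{proof}

\begin{lemma}\label{lem:composition}
Let $U$ be smooth on $\overline{B_1}$, with values in a ball on which $\|D^kN\|\leq C^{k+1}k!^s$ for all $k$. Let $\Sigma_\alpha=\partial^\alpha N(U)-DN(U)\partial^\alpha U$. Then there is $R>0$ such that, for all $n\geq1$,
\[
\frac1{n!^s}\sum_{|\alpha|=n}\epsilon^{\alpha_d}\|\chi^n\Sigma_\alpha\|\leq\sum_{k=2}^nR^k\sum_{\substack{n_1+\dots+n_k=n\\ n_i\geq1}}[U]_{n_1}\cdots[U]_{n_k}.
\]
\end{lemma}

\begin{proof}
The Fa\`a di Bruno formula reads
\[
\Sigma_\alpha=\sum_{k=2}^n\frac1{k!}\sum_{\substack{\alpha^1+\dots+\alpha^k=\alpha\\ \alpha^i\neq0}}\frac{\alpha!}{\alpha^1!\cdots\alpha^k!}\,D^kN(U)\big(\partial^{\alpha^1}U,\dots,\partial^{\alpha^k}U\big).
\]
Let $n_i=|\alpha^i|$. The multinomial coefficient is at most $n!/(n_1!\cdots n_k!)$. Both $\chi^n$ and $\epsilon^{\alpha_d}$ split among the $k$ factors. By the chain rule, $\|D^kN(U)\|\leq C^kk!^s$ in $H^2(B_1)$. Using the product inequality in $H^2$, we see that the coefficient of $[U]_{n_1}\cdots[U]_{n_k}$ is at most
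\[
R^k\Big(\frac{k!\,n_1!\cdots n_k!}{n!}\Big)^{s-1}.
\]
It remains to check that $k!\,n_1!\cdots n_k!\leq n!$. Equality holds when all $n_i=1$. Increasing one of the $n_i$ by one multiplies the left side by $n_i+1$, and the right side by $n+1\geq n_i+1$.
\end{proof}

\begin{thebibliography}{DHM}

\bibitem[AM]{AM} S.~Alinhac and G.~M\'etivier, \emph{Propagation de l'analyticit\'e locale pour les solutions de l'\'equation d'Euler}, Arch. Rational Mech. Anal. \textbf{92} (1986), 287--296.

\bibitem[A]{A} V.~Arnold, \emph{Sur la g\'eom\'etrie diff\'erentielle des groupes de Lie de dimension infinie et ses applications \`a l'hydrodynamique des fluides parfaits}, Ann. Inst. Fourier \textbf{16} (1966), 319--361.

\bibitem[BB]{BB} C.~Bardos and S.~Benachour, \emph{Domaine d'analycit\'e des solutions de l'\'equation d'Euler dans un ouvert de $\R^n$}, Ann. Scuola Norm. Sup. Pisa Cl. Sci. \textbf{4} (1977), 647--687.

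\bibitem[BMP]{BMP} J.~Benn, G.~Misio\l ek, and S.~C.~Preston, \emph{The exponential map of the group of area-preserving diffeomorphisms of a surface with boundary}, Arch. Ration. Mech. Anal. \textbf{229} (2018), 1015--1035.

\bibitem[Bre]{Bre} Y.~Brenier, \emph{The least action principle and the related concept of generalized flows for incompressible perfect fluids}, J. Amer. Math. Soc. \textbf{2} (1989), 225--255.

\bibitem[Bru]{Bru} M.~Bruveris, \emph{Regularity of maps between Sobolev spaces}, arXiv:1602.06558.

\bibitem[CK]{CK} A.~Constantin and B.~Kolev, \emph{Geodesic flow on the diffeomorphism group of the circle}, Comment. Math. Helv. \textbf{78} (2003), 787--804.

\bibitem[CKV]{CKV} P.~Constantin, I.~Kukavica, and V.~Vicol, \emph{Contrast between Lagrangian and Eulerian analytic regularity properties of Euler equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{33} (2016), 1569--1588.

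\bibitem[CC]{CC} A.~D.~D.~Craik and W.~O.~Criminale, \emph{Evolution of wavelike disturbances in shear flows: a class of exact solutions of the Navier--Stokes equations}, Proc. Roy. Soc. London Ser. A \textbf{406} (1986), 13--26.

\bibitem[DHM]{DHM} T.~D.~Drivas, P.~Heslin, and G.~Misio\l ek, \emph{Distance geometry and a hydrodynamical Hopf--Rinow criterion}, arXiv:2610.03926.

\bibitem[EM]{EM} D.~G.~Ebin and J.~Marsden, \emph{Groups of diffeomorphisms and the motion of an incompressible fluid}, Ann. of Math. \textbf{92} (1970), 102--163.

\bibitem[EMP]{EMP} D.~G.~Ebin, G.~Misio\l ek, and S.~C.~Preston, \emph{Singularities of the exponential map on the volume-preserving diffeomorphism group}, Geom. Funct. Anal. \textbf{16} (2006), 850--868.

\bibitem[H]{H} P.~Heslin, \emph{Two-point boundary value problems on diffeomorphism groups}, arXiv:2110.12278.

\bibitem[KLT]{KLT} T.~Kappeler, E.~Loubet, and P.~Topalov, \emph{Riemannian exponential maps of the diffeomorphism groups of $\mathbb T^2$}, Asian J. Math. \textbf{12} (2008), 391--420.

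\bibitem[Ka]{Ka} K.~Kato, \emph{New idea for proof of analyticity of solutions to analytic nonlinear elliptic equations}, SUT J. Math. \textbf{32} (1996), 157--161.

\bibitem[KMS]{KMS} B.~Khesin, G.~Misio\l ek, and A.~Shnirelman, \emph{Geometric hydrodynamics in open problems}, arXiv:2205.01143.

\bibitem[Ko1]{Ko1} H.~Komatsu, \emph{The implicit function theorem for ultradifferentiable mappings}, Proc. Japan Acad. Ser. A \textbf{55} (1979), 69--72.

\bibitem[Ko2]{Ko2} H.~Komatsu, \emph{Ultradifferentiability of solutions of ordinary differential equations}, Proc. Japan Acad. Ser. A \textbf{56} (1980), 137--142.

\bibitem[KV]{KV} I.~Kukavica and V.~Vicol, \emph{On the analyticity and Gevrey class regularity up to the boundary for the Euler equations}, Nonlinearity \textbf{24} (2011), 765--796.

\bibitem[Lb]{Lb} D.~Le Bail, \emph{Analyticit\'e locale pour les solutions de l'\'equation d'Euler}, Arch. Rational Mech. Anal. \textbf{95} (1986), 117--136.

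\bibitem[Mo]{Mo} C.~B.~Morrey, Jr., \emph{Multiple integrals in the calculus of variations}, Springer, 1966.

\bibitem[P1]{P1} S.~C.~Preston, \emph{On the volumorphism group, the first conjugate point is always the hardest}, Comm. Math. Phys. \textbf{267} (2006), 493--513.

\bibitem[P2]{P2} S.~C.~Preston, \emph{The WKB method for conjugate points in the volumorphism group}, arXiv:0710.3870.

\bibitem[ZF]{ZF} V.~Zheligovsky and U.~Frisch, \emph{Time-analyticity of Lagrangian particle trajectories in ideal fluid flow}, J. Fluid Mech. \textbf{749} (2014), 404--430.

\end{thebibliography}

\end{document}
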